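\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\vol}{vol}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}

\begin{document}

\title[Magnetic billiards]{On magnetic billiards integrable on a part of the phase cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bialy proved that a totally integrable billiard in a weak constant magnetic field on a surface of constant curvature is circular. We show that integrability up to rotation number $1/2$ is enough. For tables sufficiently $C^{20}$-close to a circle we show that any prescribed neighbourhood of one end of the phase cylinder is enough, in every non-zero field, weak or strong. This proves the near-boundary magnetic Birkhoff conjecture locally at circles, on the plane, the sphere and the hyperbolic plane.
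\end{abstract}

\maketitle

\section{Introduction and the results}

Let $S$ be the plane, the sphere or the hyperbolic plane, of curvature $K=0,1,-1$. Let $\gamma\subset S$ be a simple closed $C^2$ curve of length $P$ and geodesic curvature $k>0$, oriented counterclockwise. A ball travels inside $\gamma$ along Larmor arcs, that is, arcs of constant signed geodesic curvature $\beta$, and is reflected elastically. The field is \emph{weak} if $|\beta|<\min k$ and \emph{strong} if $|\beta|>\max k$.

In both cases we get a map $T$ of the cylinder $\Omega=\gamma\times(0,\pi)$. It preserves $d\mu=\sin\phi\,dx\,d\phi$, where $x$ is the arc length and $\phi$ is the angle with $\gamma$. It is a twist map in a weak field, but not in a strong one \cite{RB,BK}. Changing the orientation of $S$ exchanges $\pm\beta$ and the two ends of $\Omega$, so we consider only the end $\phi=0$.

\begin{definition}
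We call $T$ integrable on a set $\mathcal A\subset\Omega$ if every point of $\mathcal A$ lies on a $T$-invariant non-contractible simple closed curve.
\end{definition}

The magnetic Birkhoff conjecture, which goes back to \cite{RB}, says that for $\beta\ne0$ only circles are integrable. Bialy \cite{B12} proved this for weak fields and $\mathcal A=\Omega$. Our first theorem keeps his class of tables and reduces $\mathcal A$. Let $x_0<x_1<x_2$ be the lifted coordinates of three consecutive reflections, and let $\Omega_{1/2}=\{(x_0,\phi_0):x_2-x_0\le P\}$.

\begin{theorem}\label{half}
If the field is weak and $T$ is integrable on $\Omega_{1/2}$, then $\gamma$ is a circle.
\end{theorem}

Our main result allows an arbitrarily thin collar, and it includes strong fields. Let $(\rho,\theta)$ be geodesic polar coordinates on $S$.

\begin{theorem}\label{main}
Let the circle $\rho=R$ have curvature $k_0>0$, let $\beta\ne0,\pm k_0$, and let $0<\delta<\pi$. There is $\eta>0$ with the following property. If $\gamma$ is given by $\rho=f(\theta)$ with $\|f-R\|_{C^{20}}<\eta$, and $T$ is integrable on $\{0<\phi<\delta\}$, then $\gamma$ is a circle.
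\end{theorem}

\begin{remark}
The condition $\beta\neq0$ is necessary, because of ellipses \cite{V}. The values $\pm k_0$ are those at which the field is neither weak nor strong. Bialy asks in \cite{Open} whether total integrability forces a circle in a strong field. Theorem \ref{main} answers this positively near circles, for every strong field. The full conjecture would be Theorem \ref{main} without the closeness assumption. We do not prove that, and our $\eta$ depends on $\delta$ and is not effective.
\end{remark}

\begin{remark}
For a circle, $\Omega_{1/2}$ carries the fraction $\frac12(1-\beta/k)$ of the measure. For $\beta=0$ time reversal exchanges $\Omega_{1/2}$ with the rest of the cylinder, but for $\beta\neq0$ there is no such symmetry. Hopf's method was used below a curve of periodic points in \cite{BM22}, for ordinary billiards. Other rigidity results for magnetic billiards assume an integral polynomial in the velocity \cite{BM16,BM19,BMS,Bh}, or a rotational symmetry of the table \cite{B26}.
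\end{remark}

\begin{remark}
For $\beta=K=0$, local rigidity was studied in \cite{ADK} and, for thin collars, in \cite{HKS,Ko}. The preprints \cite{O1,O2} settle the near-boundary conjecture in that case. The estimates of Section \ref{near} follow the scheme of \cite{La,ADK}, with chain estimates like those of \cite{O1}. The arithmetic of roots of unity was used in the local Birkhoff problem by Koval \cite{Ko}.
\end{remark}

Theorem \ref{main} is proved as follows. A sequence of counterexamples, rescaled by complex rotations, converges to a formal table with only positive Fourier modes (Section \ref{near}). Such a table has a formal first integral whose coefficients are rational functions with poles at the resonances (Section \ref{onesided}). Integrability removes the poles in the collar, and Galois conjugation then removes all but finitely many poles (Section \ref{galois}). This makes the system algebraic, which is impossible for $\beta\neq0$ (Section \ref{rigid}).

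\section{Santal\'o and mirror formulas on a half of the cylinder}

Put $\sn\rho=\rho,\ \sin\rho,\ \sinh\rho$ for $K=0,1,-1$, and $\cs=\sn'$, $\ct=\cs/\sn$. In this section we assume the hypotheses of Theorem \ref{half}. Let $A$ be the area of the table and $l(x,\phi)$ the length of a link. Let $Y$ solve $Y''+(K+\beta^2)Y=0$ with $Y(0)=0$, $Y'(0)=1$. By Birkhoff's theorem \cite{He}, the invariant curves are graphs over $\gamma$.

\begin{lemma}
The curve $\gamma$ has constant width $d$, and its average curvature is $k_0=\ct(d/2)$. There is $\phi_0$, depending only on $K,\beta,d$, such that the set $\{\phi<\phi_0\}$ is invariant and lies in $\Omega_{1/2}$.
\end{lemma}

\begin{proof}
For every $x_0$ there is an angle for which $x_2-x_0=P$. This state lies on an invariant graph, so it is $2$-periodic. The twist condition means that $Y(l)>0$ on $\Omega$, so links are shorter than half a Larmor circle. Hence the two links of the orbit are mirror images in their common chord. By the reflection law the chord is normal to $\gamma$ at both ends.

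Thus every normal is a double normal, and by the first variation formula its length $d$ is constant. The angle $\phi_0$ between the links and $\gamma$ is determined by $K,\beta,d$. The curve $\phi=\phi_0$ is invariant, and the twist condition gives $x_2-x_0<P$ below it.

The other end $x'$ of the normal at $x$ satisfies $dx'/dx=k\sn d-\cs d$. Integration gives $\int k\,dx=P\ct(d/2)$.
\end{proof}

\begin{lemma}\label{santalo}
We have $\int_{\phi<\phi_0}l\,d\mu=\pi A+cP$, where $c$ depends only on $K,\beta,d$.
\end{lemma}

\begin{proof}
For every field $b$ between $0$ and $\beta$, the arcs over the double normals form an invariant curve $\phi=\phi_0(b)$. The corresponding integral is the Liouville volume of the set $U_b$ of unit vectors tangent to links with $\phi<\phi_0(b)$. Reversal of velocities exchanges $U_0$ and its complement, up to a null set. So $\vol U_0=\pi A$.

Fix a segment of length $d$. Let $\sigma_b(t)$, $0\le t\le1$, be the unit tangent lift of the short arc of curvature $b$ over it. Let $g_x$ be the orientation-preserving isometry taking the segment to the double normal at $x$. Over the interior of the table, $U_b$ is bounded by the cylinder $g_x\sigma_b(t)$. Hence, with a sign independent of $\gamma$,
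$$\frac{d}{db}\vol U_b=\pm\int_0^1\!\!\int_0^P\vol(\xi_x,\partial_t\sigma_b,\partial_b\sigma_b)\,dx\,dt,\qquad \xi_x=g_x^{-1}\partial_xg_x .$$
This depends linearly on the Killing field $\int_0^P\xi_x\,dx$. A Killing field is determined by its values at the two ends of the segment. Here these values are perpendicular to the segment and have lengths $\int dx=\int dx'=P$. So the field is $P$ times a field independent of $\gamma$. Now integrate in $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{half}]
Orbits on invariant graphs have no conjugate points. Hopf's limit construction \cite{B93} works orbit by orbit. It gives a measurable invariant line field on $\{\phi<\phi_0\}$, spanned along each orbit by a variation with all $\delta x_n>0$. The normal component of this variation has opposite signs at the two ends of a link, so it vanishes at some distance $a(x,\phi)\in(0,l)$ from the start. Put $a_-=(l-a)\circ T^{-1}$. The magnetic mirror formula \cite[Section 2]{B12} reads
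$$\frac{Y'}{Y}(a)+\frac{Y'}{Y}(a_-)=\frac{2(k(x)-\beta\cos\phi)}{\sin\phi}>0 .$$

Let $Z$ be the inverse of $Y'/Y$ on the initial interval where $Y'/Y>0$. It is convex and decreasing. As in \cite{W,B12},
$$a+a_-\ge2Z\Big(\frac{k(x)-\beta\cos\phi}{\sin\phi}\Big).$$
Indeed, for $K+\beta^2\le0$ the function $Y'/Y$ is convex. For $K+\beta^2>0$ one uses $\cot s+\cot t\ge2\cot\frac{s+t}2$, which holds for $s,t\in(0,\pi)$ when the left side is positive.

Integrate over $\{\phi<\phi_0\}$ and apply Jensen's inequality in $x$:
$$\pi A+cP\ge P\int_0^{\phi_0}2Z\Big(\frac{k_0-\beta\cos\phi}{\sin\phi}\Big)\sin\phi\,d\phi .$$
The circle of diameter $d$ has curvature $k_0>|\beta|$. For it $a=a_-=l/2$ and equality holds. If its area and length are $A_0,P_0$, we conclude that $s=A/P\ge s_0=A_0/P_0$.

By Gauss--Bonnet, $2\pi=P(k_0+Ks)$, so
$$P^2-4\pi A+KA^2=P^2(1-2k_0s-Ks^2).$$
The last bracket vanishes at $s_0$. It decreases on $[s_0,s]$, because $k_0+Ks$ and $k_0+Ks_0$ are positive. So the isoperimetric deficit of $\gamma$ is not positive, and $\gamma$ is a circle.
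\end{proof}

\section{Resonances of the circular billiard}

From now on $R$, $k_0=\ct R$ and $\beta$ are as in Theorem \ref{main}. Put $\alpha(\rho)=\int_0^\rho\sn$ and $r(\rho)=\alpha(\rho)/\sn\rho$. Then
$$\sn\rho=\frac{2r}{1+Kr^2},\qquad\ct\rho=\frac{1-Kr^2}{2r},$$
so $\sn,\cs,\alpha\in\Q(r)$. Let $r_0=r(R)$.

Write a unit vector at the point $p=(\rho,\theta)$ as $\dot p=\cos\psi\,e_\theta-\sin\psi\,e_\rho$, and put $v=e^{i\psi}$, $\zeta=e^{i\theta}$. The Killing fields $\sn\rho\,e_\theta$ and $\zeta(\cs\rho\,e_\theta-ie_\rho)$ give the following integrals of the motion along Larmor arcs:
\begin{align*}
I&=I(\rho,v)=\sn\rho\cos\psi-\beta\alpha(\rho),\\
W&=\zeta\,w(\rho,v),\qquad w(\rho,v)=\cs\rho\cos\psi-\beta\sn\rho+i\sin\psi .
\end{align*}
With $w^*=w(\rho,1/v)$, a direct computation gives
\begin{gather}
w-w^*=v-v^{-1},\qquad w+w^*=2(I\ct\rho-\beta r),\label{ww}\\
ww^*=Q(I):=1-2\beta I-KI^2,\label{Q}\\
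dI\wedge dW/W=i\,d\big(\langle\dot p,dp\rangle-\beta\alpha\,d\theta\big).\label{form}
\end{gather}

We omit the argument $\rho$ when $\rho=R$. The billiard map of the circle is
$$(\zeta,v)\mapsto(\lambda(v)\zeta,v),\qquad\lambda(v)=w(v)/w(1/v).$$
Since $w(\pm1)=(\pm k_0-\beta)\sn R\ne0$, formula \eqref{ww} shows that $w$ and $w^*$ have no common zero, that $\lambda(\pm1)=1$, and that $\lambda'(\pm1)\neq0$.

Define polynomials $D_n(I;\rho)$ by
$$w^n-(w^*)^n=(v-v^{-1})D_n(I;\rho).$$
The coefficients of $v^{\pm1}$ in $w$ are $(\cs\rho\pm1)/2$, and $\cs R>0$. So $D_n=D_n(\cdot\,;R)$ has degree exactly $n-1$. Also $D_n(I(\pm1))=nw(\pm1)^{n-1}\ne0$.

We call the roots of the polynomials $D_n$ \emph{resonances}. They are the values $I(v)$ for which $\lambda(v)\neq1$ is a root of unity. By \eqref{ww} and \eqref{Q}, the roots of $D_n$ are the roots of the quadratic equations
\begin{equation}\label{res}
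4\lambda(k_0I-\beta r_0)^2=(\lambda+1)^2Q(I),\qquad\lambda^n=1,\quad\lambda\ne1 .
\end{equation}
The discriminant of \eqref{res} is $4(\lambda+1)^2\Delta(\lambda)$, where
$$\Delta(\lambda)=(K+\beta^2)(\lambda+1)^2+4(k_0^2-\beta^2)\lambda .$$
This polynomial is palindromic and $\Delta(\pm1)\ne0$. So it has two simple non-zero roots, unless $K+\beta^2=0$.

For $\lambda$ near $1$, denote by $I^\pm(\lambda)$ the root of \eqref{res} near $I(\pm1)$. Thus $I^+(\lambda)=I(e^{i\phi})$ for a small $\phi>0$.

\section{One-sided tables and their first integrals}\label{onesided}

A \emph{one-sided table} is a formal series
$$\rho(\zeta)=R+\sum_{n\ge2}\kappa_n\zeta^n,\qquad\kappa_n\in\C .$$
Define $u(\zeta)=1+O(\zeta)$ and the map $\Pi$ by
$$u^2=\frac{\sn\rho+\zeta\rho'}{\sn\rho-\zeta\rho'},\qquad \Pi(\zeta,v)=\big(I(\rho,uv),\ \zeta w(\rho,uv)\big).$$
For a real table, the same formula for $u$ gives the tangent direction. With $v=e^{i\phi}$, the points $\Pi(\zeta,v)$ and $\Pi(\zeta,1/v)$ then describe the outgoing and the incoming arc. So in both settings the billiard map $(\zeta,v)\mapsto(\zeta_1,v_1)$ is given by
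\begin{equation}\label{map}
\Pi(\zeta_1,1/v_1)=\Pi(\zeta,v).
\end{equation}

\begin{lemma}\label{integral}
There is a unique series $F=I+\sum_{n\ge1}F_n(I)W^n$ with rational coefficients $F_n$ such that $F\circ\Pi$ is invariant under $v\mapsto1/v$. The finite poles of $F_n$ are resonances, and $F_n=O(I^{1-n})$ at infinity. The function $F_n+n\kappa_n/D_n$ depends only on the $\kappa_j$ with $j<n$.
\end{lemma}

\begin{proof}
The coefficients of the powers of $\zeta$ in both components of $\Pi$ are linear combinations of $v,1,v^{-1}$. The coefficient of $\zeta^n$ in $F\circ\Pi$ is $F_n(I(v))w(v)^n+G_n(v)$, where $G_n$ involves only the $F_j$ with $j<n$. Invariance means that
$$F_nD_n=-\frac{G_n(v)-G_n(1/v)}{v-v^{-1}} .$$
The right side is invariant under $v\mapsto1/v$, so it is rational in $I$. Its finite poles are poles of earlier coefficients.

By induction, a term of $G_n$ which contains $F_j^{(i)}$ is $O(I^{1-j-i}I^iI^j)=O(I)$ as $v\to0,\infty$. Hence $F_nD_n=O(1)$. Finally, $\kappa_n$ enters $u$ first as $n\kappa_n\zeta^n/\sn R$, and contributes $n\kappa_n(v-v^{-1})$ to $G_n(v)-G_n(1/v)$.
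\end{proof}

A resonance is \emph{$n$-regular} if it is not a pole of $F_1,\dots,F_n$. It is \emph{regular} if this holds for all $n$.

Fix a resonance $I_*=I(v_*)$, and let $q$ be the order of $\lambda(v_*)$. Put $y=I-I_*$ and $\cO=\C[[y,W]]$. The maps $\Pi(\zeta,v^{\pm1})$ are formally invertible at $(0,v_*)$. In the coordinates $y,W$, the map \eqref{map} becomes a formal automorphism
$$T(y,W)=\big(y+O(W),\ W(\lambda(y)+O(W))\big).$$
It preserves $F\in\C((y))[[W]]$. It also preserves $\omega_0=dy\wedge dW/W$. Indeed, over the table the form \eqref{form} equals $i\,d(\cos\phi\,dx)$, which is even in $\phi$.

Let $h(y)$ be the germ with $h(0)=h'(0)=0$ and $h'=\log\lambda^q$. Substitutions such as $h(F-I_*)$ are defined by Taylor expansion in powers of $W$.

\begin{lemma}\label{ham}
\begin{enumerate}
\item[(a)] The series $H=h(F-I_*)$ belongs to $\cO$.
\item[(b)] If $I_*$ is regular, then $T^q$ fixes the curve $F=I_*$ pointwise.
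\item[(c)] If $\lambda'(v_*)\ne0$ and $T^q$ fixes pointwise a formal curve $y=y_0(W)$ through the origin, then $I_*$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
The linear part of $T^q$ is unipotent. So the derivation
$$X=\sum_{j\ge1}\frac{(-1)^{j-1}}j\big((T^q)^*-1\big)^j$$
of $\cO$ is defined, commutes with $T$, and satisfies $\exp X=(T^q)^*$. We have $Xy=O(W)$ and $XW=W(h'(y)+O(W))$. The coefficients of $\exp(tX)\omega_0-\omega_0$ are polynomials in $t$ which vanish at all integers. So $X$ preserves $\omega_0$.

It follows that $-i_X\omega_0$ is closed and has no pole. It equals $dH$ for some $H\in\cO$ with $H(y,0)=h(y)$, and $H\circ T=H$. The series $H-h(F-I_*)$ is invariant and vanishes at $W=0$. Its lowest term $g(y)W^n$ would satisfy $g\cdot(\lambda^n-1)=0$. So the series is zero, which proves (a).

If $F\in\cO$, then $dH$, and hence $X$, vanishes on $F=I_*$. This proves (b).

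In (c), the defining series shows that $X$, and hence $dH$, vanishes on the curve. So $(y-y_0)^2$ divides $H$. Since $h$ has order exactly two, the quotient is a unit, and $h=\chi^2$ for a local coordinate $\chi$. Therefore $\chi(F-I_*)=\pm\sqrt H\in\cO$, and $F\in\cO$.
\end{proof}

\section{Galois conjugation of resonances}\label{galois}

\begin{proposition}\label{almostall}
Suppose that $I^+(\lambda)$ is regular for all roots of unity $\lambda\ne1$ in an arc $J$ around $1$. Then all but finitely many resonances are regular.
\end{proposition}

For a field $E\subset\C$, let $E^c$ be its extension by all roots of unity. We use a theorem of Dvornicich and Zannier \cite[Corollary 1]{DZ}: if $E$ is a number field, $p\in E^c[x,y]$, and $p(x^m,y)$ is irreducible for every $m\ge1$, then $p(\lambda,y)$ is irreducible over $E^c$ for all but finitely many roots of unity $\lambda$.

\begin{lemma}\label{squares}
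Let $E\subset\C$ be finitely generated, and let $p\in E[x]$ have a simple non-zero root. Then $p(\lambda)$ is a square in $E^c$ for only finitely many roots of unity $\lambda$.
\end{lemma}

\begin{proof}
For a number field, apply the theorem to $y^2-p(x)$. In general we may assume that the root $x_0$ lies in $E$. Choose a finitely generated normal $\Q$-algebra $\mathcal R$ with fraction field $E$ which contains $x_0^{\pm1}$, $1/p'(x_0)$ and the coefficients of $p$.

Adjoining roots of unity is an \'etale extension, so the resulting ring $\mathcal R^c$ is normal. Thus a square root of $p(\lambda)$ in $E^c$ lies in $\mathcal R^c$. A homomorphism of $\mathcal R$ onto a number field $E'$ extends to $\mathcal R^c\to(E')^c$. It is injective on roots of unity and keeps $x_0$ simple and non-zero. This reduces the claim to $E'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{almostall}]
Shrink $J$ so that $-1\notin J$ and $\Delta\neq0$ on $J$. All automorphisms $\tau$ of $\C$ below fix $r_0$ and $\beta$. If $I_*$ is $n$-regular for $\kappa=(\kappa_j)$, then $\tau I_*$ is $n$-regular for $\tau\kappa$. We use three facts.

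\begin{enumerate}
\item[(U)] If two one-sided tables agree below order $n$, and some root of $D_n$ is $n$-regular for both, then they agree at order $n$. This follows from Lemma \ref{integral}.
\item[(P)] There is $N_0$ such that, for all $d>N_0$ and any $\tau,\tau'$, some $\lambda\ne1$ with $\lambda^d=1$ has the following property: $\lambda$, $\lambda^2$ and their preimages under $\tau,\tau'$ all lie in $J$. To see this, apply the pigeonhole principle to the $d$ points $(\lambda,\tau^{-1}\lambda,\tau'^{-1}\lambda)$ of the three-torus.
\item[(E)] Over a fixed finitely generated field, every root of unity of large order has a conjugate in any given arc. This is the equidistribution of primitive residues in a progression of bounded modulus.
\end{enumerate}

Put $E_n=\Q(r_0,\beta,\kappa_2,\dots,\kappa_n)$. Call $n>N_0$ a \emph{jump} if $\kappa_n\notin E_{n-1}$. For each jump choose $\tau_n$ which fixes $E_{n-1}$ and moves $\kappa_n$.

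\medskip\noindent\emph{Case 1: $K+\beta^2=0$.} Here $Q=(1-\beta I)^2$, and \eqref{res} becomes
$$\pm\frac{2(k_0I-\beta r_0)}{1-\beta I}=\xi+\xi^{-1},\qquad\xi^2=\lambda .$$
Fix the sign so that $\xi=1$ corresponds to $I(1)$. The resonances are then the values $I_\xi$ of one rational function over $\Q(r_0)$ at the roots of unity $\xi\neq\pm1$. After shrinking $J$ before choosing $N_0$, we have $I_\xi=I^+(\xi^2)$ whenever $\xi,\xi^2\in J$.

For a jump $n$, (P) would give a root of $D_n$ regular for both $\kappa$ and $\tau_n\kappa$, contrary to (U). So all $\kappa_n$ lie in $E_{N_0}$, and (E) finishes the proof.

\medskip\noindent\emph{Case 2: $K+\beta^2\ne0$.} We show that there are finitely many jumps. For a jump $n$ let
$$\Lambda_n=\{\lambda\ne1:\ \lambda^n=1,\ \lambda\in J,\ \tau_n^{-1}\lambda\in J\}.$$
If $\lambda\in\Lambda_n$, then $\tau_nI^+(\tau_n^{-1}\lambda)$ solves \eqref{res} and is regular for $\tau_n\kappa$. By (U) it is not $n$-regular for $\kappa$, so it equals $I^-(\lambda)$. Thus, for $\lambda\in\Lambda_n$,
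\begin{equation}\label{key}
I^-(\lambda)\text{ is regular for }\tau_n\kappa\text{ and is not $n$-regular for }\kappa .
\end{equation}
If $n<n'$ are jumps, then $\tau_{n'}\kappa$ agrees with $\kappa$ through order $n$. So \eqref{key} gives $\Lambda_n\cap\Lambda_{n'}=\emptyset$, and (P) gives
\begin{equation}\label{gcd}
\gcd(n,n')\le N_0 .
\end{equation}
Using (P), choose $\lambda_n$ with $\lambda_n,\lambda_n^2\in\Lambda_n$. These roots are distinct for distinct jumps.

We claim that $\Delta(\lambda_n)\Delta(\lambda_n^2)$ is a square in $E_{n-1}^c$. Otherwise some automorphism over $E_{n-1}^c$ fixes one of $I^+(\lambda_n)$, $I^+(\lambda_n^2)$ and sends the other to the corresponding $I^-$. By (U) it fixes $\kappa_n$. So this $I^-$ is $n$-regular for $\kappa$, contrary to \eqref{key}.

By (U) we also have $\kappa_m\in E_{m-1}(I^+(\lambda_m))$ for every jump $m$. Put $E=E_{N_0}$. Then $E_{n-1}^c$ lies in the extension of $E^c$ by the numbers $\sqrt{\Delta(\lambda_m)}$, where $m$ runs over the jumps below $n$. By Kummer theory, for some set $\mathcal M$ of such jumps,
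\begin{equation}\label{kummer}
\Delta(\lambda_n)\Delta(\lambda_n^2)\prod_{m\in\mathcal M}\Delta(\lambda_m)\quad\text{is a square in }E^c .
\end{equation}

Fix a multiple $M>3$ of $N_0!$ with $E\cap\Q^c\subset\Q(e^{2\pi i/M})$, and put $j=M+1$. By \eqref{gcd}, each prime factor of $j$ divides at most one jump. So all but finitely many jumps are coprime to $j$.

Let $n$ be such a jump, and let $M'$ be the least common multiple of $M$ and the smaller jumps. By \eqref{gcd}, $\gcd(n,M')$ divides $M$. So some automorphism of $E^c$ over $E$ fixes the $M'$-th roots of unity and sends $\lambda_n$ to $\lambda_n^j$. Multiplying \eqref{kummer} by its image, we find that
$$\Delta(x)\Delta(x^2)\Delta(x^j)\Delta(x^{2j})$$
is a square in $E^c$ at $x=\lambda_n$. The last factor has $4j$ simple non-zero roots, while the others have total degree $2j+6<4j$. By Lemma \ref{squares} there are finitely many jumps.

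So all $\kappa_n$ lie in one finitely generated field $\widetilde E$. By (E), a root of unity of large order is conjugate over $\widetilde E$ to some $\lambda\in J$. By Lemma \ref{squares}, $\Delta(\lambda)$ is not a square in $\widetilde E^c$ if the order is large. Then $I^-(\lambda)$ is conjugate to $I^+(\lambda)$. Hence all but finitely many resonances are conjugate over $\widetilde E$ to regular ones, and so are regular.
\end{proof}

\section{Rigidity of one-sided tables}\label{rigid}

\begin{proposition}\label{trivial}
If all but finitely many resonances of a one-sided table are regular, then all $\kappa_n$ vanish.
\end{proposition}

Suppose that the hypothesis holds and that $\kappa_m$ is the first non-zero coefficient. By Lemma \ref{integral},
\begin{equation}\label{first}
F=I+F_m(I)W^m+O(W^{m+1}),\qquad F_m=-m\kappa_m/D_m .
\end{equation}
Since $m\ge2$, the polynomial $D_m$ has a root, and this root is not regular.

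Recall that algebraic power series are preserved by differentiation, composition and the implicit function theorem. A non-zero algebraic series divides a non-zero polynomial, namely the constant term of its minimal equation.

\begin{lemma}
The slope $\Theta=F_W/F_I$ is a rational function of $I,W$.
\end{lemma}

\begin{proof}
At each non-regular resonance, $\Theta=H_W/H_y$ by Lemma \ref{ham}. By Weierstrass preparation, $H_y$ is a unit times a monic polynomial in $I$ over $\C[[W]]$. Let $p=\sum_{i=0}^dp_i(W)I^i$ be the product of these finitely many polynomials. Then every coefficient of $p\Theta\in\C(I)[[W]]$ is a polynomial in $I$.

By Lemma \ref{integral}, the coefficient of $W^n$ in $\Theta$ is $O(I^{-n})$. Expanding at infinity, we get $\Theta=\sum_{j\ge0}\Theta_j(W)I^{-j}$ with polynomials $\Theta_j$. They satisfy $\sum_ip_i\Theta_{i+j}=0$ for all $j\ge1$. This linear system for the $p_i$ has coefficients in $\C[W]$ and a non-zero solution over $\C((W))$. So it has a non-zero solution $\tilde p$ over $\C[W]$, and $\tilde p\,\Theta$ is a polynomial.
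\end{proof}

Put $\omega=dI+\Theta\,dW$.

\begin{lemma}
The series $r(\rho(\zeta))$ is algebraic.
\end{lemma}

\begin{proof}
Regard $\zeta,r,v$ as independent variables near $(0,r_0,1)$, with $v$ now measured from $e_\theta$. Let $\hat F$ and $\hat\omega$ be the pull-backs of $F$ and $\omega$ by $(I(\rho,v),\zeta w(\rho,v))$. Then $\hat\omega$ is rational and $d\hat F$ is a unit times $\hat\omega$. So the unique solution
$$v=U(\zeta,\rho)=1+U_m(\rho)\zeta^m+\dots$$
of $\partial_v\hat F=0$ is algebraic.

On the table $\rho=\rho(\zeta)$, the series $\hat F$ is invariant under $v\mapsto u^2/v$. Hence $U=u$ there. Put
$$V=\zeta\partial_\zeta+\sn\rho\,\frac{U^2-1}{U^2+1}\,\partial_\rho,\qquad \sigma(\zeta,\rho,v)=(\zeta,\rho,U^2/v).$$
The field $V$ is tangent to the table. So the algebraic series $\Xi=(\hat\omega\wedge\sigma^*\hat\omega)(V,\partial_v)$ vanishes for $\rho=\rho(\zeta)$. It suffices to show that $\Xi\neq0$.

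By \eqref{first}, $\hat F\circ\sigma-\hat F=\zeta^mG+O(\zeta^{m+1})$, where
$$G=-(v-v^{-1})\big(F_m(I)D_m(I;\rho)+U_m(\rho)\sn\rho\big).$$
The coefficient of $\zeta^m$ in $(d\hat F\wedge\sigma^*d\hat F)(V,\partial_v)$ is $-mG\,\partial_vI$. If $\Xi=0$, then $G=0$, so $D_m(I;\rho)/D_m(I;R)$ does not depend on $I$. A root $I_*$ of $D_m$ is then a root of $D_m(\cdot\,;\rho)$ for all $\rho$ near $R$. By \eqref{res} for the radius $\rho$, the function
$$I_*\ct\rho-\beta r=\frac{I_*}{2r}-\Big(\frac{KI_*}2+\beta\Big)r$$
takes finitely many values. This forces $I_*=\beta=0$, a contradiction.
\end{proof}

\begin{lemma}\label{rational}
There is a non-constant rational function $g_0$ such that $g_0(F)\in\C(I,W)$.
\end{lemma}

\begin{proof}
By the last lemma, $T$ is given by algebraic series at every resonance. At a regular resonance $I_*$, the non-zero algebraic series $(W\circ T^q)/W-1$ vanishes on the formal curve $F=I_*$, by Lemma \ref{ham}(b). So this curve is a branch of an irreducible algebraic curve invariant for $\omega$.

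Each such algebraic curve meets $W=0$ in finitely many points, so there are infinitely many of them. By the Darboux--Jouanolou theorem \cite{J}, a rational $1$-form on $\C^2$ with infinitely many invariant algebraic curves has a non-constant rational first integral $G$.

Replacing $G$ by $1/G$ if necessary, write $G=g_0(I)+O(W)$. The Jacobian of $F$ and $G-g_0(F)$ vanishes. A lowest term $g(I)W^n$ of $G-g_0(F)$ would give it the lowest term $ngW^{n-1}$. Hence $G=g_0(F)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trivial}]
We work at a root $I_*$ of $D_m$, so that $F\notin\cO$. Write $h=\chi^e$ with a holomorphic local coordinate $\chi(y)$, and put $Z=\chi(F-I_*)$. Then $Z^e=H\in\cO$ but $Z\notin\cO$.

The ring $\cO$ is integrally closed, so $Z$ has degree $d\ge2$ over its fraction field. By Kummer theory, $d$ divides $e$ and $Z^d$ lies in that field, hence in $\cO$. We may assume that $g_0$ is finite at $I_*$ and write
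$$g_0(I_*+y)=\sum_{j=0}^{d-1}\chi^jp_j(\chi^d)$$
with power series $p_j$. By Lemma \ref{rational}, $\sum Z^jp_j(Z^d)$ lies in the fraction field. Hence $p_j=0$ for $j>0$.

So both $g_0$ and $h$ are invariant under the germ $\iota=\chi^{-1}(e^{2\pi i/d}\chi)$. Invariance of $g_0$ shows that $\iota$ is algebraic. Invariance of $h$ gives $h'\circ\iota=h'/\iota'$, and therefore
$$\iota'\cdot h''\circ\iota=h''/\iota'+h'\cdot(1/\iota')'.$$
Here $h''$ is algebraic, while $h'=\log\lambda^q$ is transcendental. Thus $\iota'$ is constant, and $\iota$ is a non-trivial rotation of the $I$-plane about $I_*$.

This rotation multiplies the rational function $(d\log\lambda/dI)^2$ by a constant. We now locate the finite poles of this function. The form $d\log\lambda$ is regular and non-zero at the branch points $v=\pm1$ of $I(v)$. It has simple poles at the zeros of $w$ and $w^*$. So the function has simple poles at $I(\pm1)$, double poles at the zeros of $Q$, and no other finite poles.

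The rotation preserves each of these two sets, so both have centroid $I_*$. The first centroid is $-\beta\alpha(R)$. For $K=0$ the second is $1/(2\beta)$, which has the opposite sign. For $K=\pm1$ it is $-\beta/K$, and equality would give $\beta\cs R=\beta(1-K\alpha(R))=0$. Both cases are impossible.
\end{proof}

\section{Magnetic billiards near a circle}\label{near}

We now reduce Theorem \ref{main} to Propositions \ref{almostall} and \ref{trivial}. Integrability is used only through the next lemma.

\begin{lemma}\label{closing}
There is $\delta'>0$ such that the following holds for all tables close enough to the circle and integrable on $\{\phi<\delta\}$. If an orbit starts with $\phi<\delta'$ and returns to the same point of $\gamma$, then it returns with the same angle.
\end{lemma}

\begin{proof}
Since $\lambda'(1)\ne0$, we may decrease $\delta$ so that all nearby tables have the twist property for $\phi\le\delta$. Moser's invariant curve theorem \cite{He} gives an invariant graph in $\delta/3<\phi<2\delta/3$ on which all orbits are dense. An invariant simple closed curve which meets this graph coincides with it. So the invariant curves through points with $\phi<\delta/3$ stay in the twist region. By Birkhoff's theorem they are graphs.
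\end{proof}

For nearby points $p\ne p'$, let $L(p,p')$ be the integral of $\langle\dot p,dp\rangle-\beta\alpha\,d\theta$ along the short Larmor arc from $p$ to $p'$. Its differential is the difference of the values of this form at the two ends. Its derivatives of order $i\geq1$ are $O(\operatorname{dist}(p,p')^{1-i})$.

A \emph{chain} is a sequence $p_0,\dots,p_q$ on the table, with small positive steps, which is critical for the action $\sum L(p_j,p_{j+1})$ with fixed ends. For $\beta<k_0$ a chain is a billiard orbit. For $\beta>k_0$ it is an orbit read backwards, with the complementary arcs as links.

Let $\mathfrak B$ be the Banach space of bounded holomorphic $2\pi$-periodic functions on $|\operatorname{Im}\theta|<1$.

\begin{lemma}\label{chains}
For $g\in\mathfrak B$ near the constant $R$, the table $\rho=g(\theta)$ has a coordinate $z$, close to $\theta$, with the following property. For all large $q$ there is a chain from $z_0=z$ to $z_q=z+2\pi$ with
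$$z_j=z+2\pi j/q+O(q^{-2}),\qquad z_{j+1}-z_j=2\pi/q+O(q^{-3}).$$
These objects are holomorphic in $g$ and in $z$, with uniform bounds, on a neighbourhood and a strip independent of $q$. They are real for real $g$, and the construction commutes with rotations.
\end{lemma}

\begin{proof}
Let $\cD(\theta,\theta')$ be $L(p,p')$ minus the integral of $dx-\beta\alpha\,d\theta$ along the table. Then
$$d\cD=(1-\cos\phi)\,dx-(1-\cos\phi')\,dx'.$$
By the implicit function theorem, $\phi(\theta,\theta')=\frac12(k-\beta)(x'-x)+\dots$ is holomorphic across the diagonal and in $g$. Moreover $\phi'=-\phi(\theta',\theta)$. So $\cD$ is holomorphic and antisymmetric, with leading term $-\frac1{24}(k-\beta)^2(x'-x)^3$.

Take $dz$ proportional to $(k-\beta)^{2/3}dx$, with $z-\theta$ periodic and of mean zero. Then $\cD/(z'-z)^3$ is symmetric and is constant on the diagonal. Hence
\begin{equation}\label{laz}
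\cD=-c\,(z'-z)^3+O((z'-z)^5),\qquad c\ne0 .
\end{equation}
Consecutive steps $s,t$ of a chain at the vertex $z$ satisfy $\partial_1\cD(z,z+t)=\partial_1\cD(z,z-s)$. Taking square roots gives
$$t+t^3b(z,t)=s+s^3b(z,-s)$$
with $b$ holomorphic. So $t=s+O(s^4)$.

If the first step satisfies $|s-2\pi/q|\le q^{-2}$, then the first $q$ steps are $s+O(q^{-3})$, and $z_j=z+js+O(q^{-2})$. By Rouch\'e's theorem exactly one such $s$ gives $z_q=z+2\pi$.
\end{proof}

Write $[\,\cdot\,]_n$ for the $n$-th Fourier coefficient in $z$. Let $C_n(g)$ be the $n$-th coefficient of the action of this chain, with $q=|n|$. The action differs from $\sum\cD$ by a constant. So the $C_n$ are holomorphic and uniformly bounded near $R\in\mathfrak B$. They vanish on constants, and
$$C_n(g(\cdot+t))=e^{int}C_n(g).$$

If the vertices are moved radially by $\nu(z_j)$, the first variation of the action is $\sum_{j=0}^{q-1}m_j\nu(z_j)$. Here $m_j$ is the radial component of the incoming velocity minus the outgoing one. With $\mathbf n$ the outer normal,
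$$m_j=q^{-1}\mathfrak m(z_j)+O(q^{-2}),\qquad \mathfrak m=2\pi(k-\beta)\frac{dx}{dz}\langle\mathbf n,e_\rho\rangle\neq0 .$$
At a circle, the differential of $C_n$ is therefore a non-zero multiple of the $n$-th Fourier coefficient.

For real $g$, take $z_j$ as the variable of integration in the $j$-th term. We have $e^{-inz}=e^{-inz_j}(1+O(1/q))$, and $dz/dz_j=1+O(q^{-2})$ by the Cauchy estimates. Hence
\begin{equation}\label{row}
\Big[\sum_jm_j\nu(z_j)\Big]_n=[\mathfrak m\nu]_n+O(\|\nu\|_{L^2}/q),\qquad q=|n| .
\end{equation}

\begin{lemma}\label{stability}
There are $N$ and $C$ with the following property. Let $f$ be a table as in Lemma \ref{closing}, let $g\in\mathfrak B$ be real, and let both be close enough to $R$. If the Fourier coefficients of $f$ and $g$ in $\theta$ agree for $|n|\le N$, then
$$\|f-g\|_{C^2}\le C\sup_{|n|>N}|C_n(g)|^{1/2}.$$
\end{lemma}

\begin{proof}
Put $\nu=f-g$, $\sigma=\|\nu\|_{L^2}$ and $\varsigma=\|\nu\|_{C^2}$. We may assume that $\sigma>0$. By interpolation, $\varsigma\le C\|\nu\|_{H^3}\le C\sigma^{17/20}$.

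Let $\Phi_f,\Phi_g$ be the actions of $q$ links on the two tables. We regard both as functions of the interior vertices, in the coordinate $z$ of $g$, with ends $z$ and $z+2\pi$. We use the supremum norm on vertices.

By \eqref{laz}, the Hessian of $\Phi_g$ at its chain is a discrete Dirichlet Laplacian with weights comparable to $1/q$, plus a diagonal matrix of size $O(q^{-4})$. So it is $O(1/q)$ and its inverse is $O(q^3)$. Where the steps are comparable to $1/q$, the third derivative of $\Phi_g$ is $O(q^2)$. There the gradient and the Hessian of $\Phi_f-\Phi_g$ are $O(q\varsigma)$ and $O(q^2\varsigma)$.

If $q^9\varsigma$ is small, the contraction principle gives a chain for $f$ at distance $O(q^4\varsigma)$ from the chain for $g$. It depends differentiably on $z$, and its action is
$$\Phi_g+\sum_jm_j\nu(z_j)+O(q^8\varsigma^2).$$
For $q>N$ and $N$ large, Lemma \ref{closing} shows that its initial and final angles agree. So its action does not depend on $z$. By \eqref{row},
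$$|[\mathfrak m\nu]_n|\le|C_n(g)|+C\sigma/|n|+C|n|^8\varsigma^2 .$$

We use this for $N<|n|\le N_1=\sigma^{-1/15}$, which is allowed since $N_1^9\varsigma=O(\sigma^{1/4})$. The modes $|n|>N_1$ of $\mathfrak m\nu$ have $L^2$-norm $O(N_1^{-20})=o(\sigma)$. The modes $|n|\le N$ are $o(\sigma)$ as $g\to R$, because $z\to\theta$ and $\mathfrak m$ tends to a constant. Also $N_1^{17/2}\varsigma^2=o(\sigma)$. Parseval's identity gives
$$\sigma\le CN^{-1/2}\sigma+o(\sigma)+C\sigma^{-1/30}\sup_{|n|>N}|C_n(g)|,$$
with $C$ independent of $N$. Fix $N$ large. Then $\sigma^{31/30}\le C\sup|C_n(g)|$, and the interpolation bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that there are non-circular tables $f_i\to R$ in $C^{20}$, all integrable on $\{\phi<\delta\}$. By the implicit function theorem, we can move them by isometries tending to the identity so that their Fourier modes $\pm1$ vanish. Let $R_i$ be the mean of $f_i$, and let $a^i=(a^i_n)_{2\le|n|\le N}$ be its low Fourier coefficients.

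\medskip\noindent\emph{A formal solution.} Give the variable $a_n$ weight $n$. For $R'$ near $R$, solve the equations $C_n(g)=0$, $|n|>N$, by a formal series
$$g(R',a)=R'+\sum_{2\le|n|\le N}a_ne^{in\theta}+\sum_{d\ge2}g_d(R',a).$$
Here $g_d$ is homogeneous of degree $d$ in $a$ and has only modes $|n|>N$. By the form of the differential of $C_n$ at a circle, the $g_d$ are determined uniquely, one after another. By rotational symmetry, the $n$-th mode contains only monomials of weight $n$. In particular $g_d$ is a trigonometric polynomial. It is real when $a_{-n}=\bar a_n$ for all $n$.

Let $g^M$ be the truncation at degree $M$. The functions $C_n(g^M(R',a))$ are uniformly bounded on a polydisc and vanish to order $M+1$ at $a=0$. By the Schwarz lemma they are $O(|a|^{M+1})$, uniformly in $n$. So Lemma \ref{stability} gives, for every fixed $M$ and large $i$,
\begin{equation}\label{approx}
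\|f_i-g^M(R_i,a^i)\|_{C^2}\le C_M|a^i|^{M/2}.
\end{equation}
In particular $a^i\ne0$, since $f_i$ is not a circle.

\medskip\noindent\emph{Rescaling.} Put $\epsilon_i=\max_{2\le n\le N}|a_n^i|^{1/n}$, so that $\epsilon_i\to0$ and $|a^i_{\pm n}|\le\epsilon_i^n$. Along a subsequence, $a_n^i/\epsilon_i^n\to\kappa_n$ for $2\le n\le N$, and these limits are not all zero. Substitute $a_n=\kappa_n$ and $a_{-n}=0$ into $g(R,a)$. Each Fourier mode becomes a finite sum, and we get a non-trivial one-sided table $\rho(\zeta)$.

\medskip\noindent\emph{Regularity of the resonances in the collar.} Fix a small $\phi_*\in(0,\delta')$ such that $\lambda(v_*)$, $v_*=e^{i\phi_*}$, is a root of unity. Let $q$ be its order. Since $\lambda'(v_*)\ne0$, every table $f$ near the circle has a unique graph near $\phi=\phi_*$ on which $T^q$ preserves $\theta$. Let $B_n(f)$ be the Fourier coefficients, in $\theta$, of the increment of $\phi$ under $T^q$ on this graph.

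The functionals $B_n$ are Lipschitz in the $C^2$-norm on the tables considered, and they are holomorphic near $R\in\mathfrak B$. Under rotations they transform like the $C_n$. By Lemma \ref{closing}, $B_n(f_i)=0$. So \eqref{approx} gives
$$B_n(g^M(R_i,a^i))=O(\epsilon_i^M).$$

Let $0\le n<M$. The function $B_n(g^M(R',a))$ contains only monomials of weight $n$. At $a^i$, those which involve a negative index contribute $O(\epsilon_i^{n+4})$ in total, by the Cauchy estimates. Divide by $\epsilon_i^n$ and let $i\to\infty$. We find that the finite sum of the remaining monomials vanishes at $R'=R$, $a=(\kappa_2,\dots,\kappa_N)$.

By weighted homogeneity, $B_n(g^M(R,a))=0$ for $a_j=t^j\kappa_j$, $a_{-j}=0$ and small $t$. For these data $g^M$ is a polynomial in $\zeta$ which agrees with $\rho(t\zeta)$ through order $M$. The equations \eqref{map}, the graph and the increment are then holomorphic in $|\zeta|\le1$, and the $B_n$ are the Taylor coefficients of the increment.

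Since $M$ is arbitrary, the formal increment for the one-sided table is zero. So $T^q$ fixes pointwise a formal curve transverse to $W=0$ at $I(v_*)$. By Lemma \ref{ham}(c), this resonance is regular.

Thus the hypothesis of Proposition \ref{almostall} holds. By Proposition \ref{trivial}, all $\kappa_n$ vanish. This contradiction proves the theorem.
\end{proof}

\end{document}
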